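\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{palatino}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\title[Hypersurfaces of section]{Hypersurfaces of section in higher dimensions: non-existence and generic dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we show that the existence theory of global surfaces of section for Reeb flows does not extend beyond dimension three. In every odd dimension at least five, we construct strictly convex energy levels, arbitrarily close to the round sphere, which have no hypersurface of section. We then prove that a $C^\infty$-generic Reeb flow on any closed contact $5$-manifold is adapted to no open book. Finally, we consider the $5$-dimensional flows which are adapted to a given open book, as happens in the spatial restricted three-body problem. An open and dense set of them has horseshoes away from the binding, which confirms a suggestion of Moreno.
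\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the reach of Poincar\'e's method of sections in dimensions five and higher. The model is the spatial circular restricted three-body problem (SCR3BP). Its regularized low-energy levels are contact $5$-manifolds, and they carry an open book whose pages are global hypersurfaces of section and whose binding is the planar problem. One wants to know whether this structure is to be expected of a general Reeb flow, as it is in dimension three, and what it implies for the orbits off the binding. We will:
\begin{enumerate}
\item Show that the Hofer--Wysocki--Zehnder theorem on convex energy levels fails in every odd dimension above three (see Theorem \ref{thm:convex});
\item Prove that, on every closed contact $5$-manifold, the Reeb flows adapted to some open book form a meagre set (see Theorem \ref{thm:generic});
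\item Prove that the binding of an adapted open book is never normally hyperbolic, which gives open sets of flows adapted to no open book (see Theorem \ref{thm:normal});
\item Prove that a generic adapted flow in dimension five has positive topological entropy, generated by orbits off the binding (see Theorem \ref{thm:spatial}).
\end{enumerate}

\textbf{Extended introduction.} In dimension three, sections are the rule. Hofer--Wysocki--Zehnder \cite{HWZ} proved that the Reeb flow on every strictly convex hypersurface in $\R^4$ is adapted to an open book with disk-like pages. On an arbitrary closed contact $3$-manifold, a $C^\infty$-generic Reeb flow has a Birkhoff section \cite{CM,CDHR} and positive topological entropy \cite{CDHR}. See \cite{LS} for recent applications of this circle of ideas to the planar three-body problem.

In dimension five, Moreno--van Koert \cite{MvK} found the open book for the SCR3BP mentioned above. Moreno \cite{Mo} then built a higher-dimensional version of the foliations of \cite{HWZ}, for flows adapted to an iterated planar (IP) open book. There the open book is a hypothesis, and in the SCR3BP it comes from a symmetry. It is remarked in \cite{MvK} that higher-dimensional invariant sets are hard to find and tend to be unstable. However, we know of no earlier proof that sections can fail to exist for convex or for generic flows. Destroying one binding by a perturbation is not enough, since a new one, of unbounded complexity, might appear elsewhere.

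In the outlook of \cite{Mo}, it is suggested that a generic adapted flow on any IP contact $5$-manifold has positive entropy generated by spatial orbits. Entropy on the binding is supplied by \cite{CDHR}, so the question is about the other orbits. We answer it for all open books in dimension five.

\smallskip

\textbf{Setup.} Let $(M,\xi)$ be a closed co-oriented contact manifold of dimension $2n+1$, with $n\geq 2$. Let $\mathcal C(\xi)$ be the space of contact forms defining $\xi$, with the $C^\infty$-topology. A property is \emph{generic} if it holds on a residual set. We write $R$ for the Reeb vector field of $\alpha$.

A \emph{hypersurface of section} is a $C^1$-immersion $P\to M$ of a non-empty compact $2n$-manifold, such that $R$ is transverse to the interior of $P$ and tangent to $\partial P$. We do not ask that it meet every orbit. Global hypersurfaces of section, and the analogues of Birkhoff sections, are special cases.

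An \emph{open book} $(B,\theta)$ consists of a smooth closed submanifold $B$ of codimension two, and a fibration $\theta:M\setminus B\to S^1$ which equals $\arg w$ in a neighbourhood $B\times\mathbb D^2\ni(b,w)$. The form $\alpha$ is \emph{adapted} to it if $\alpha|_B$ is a positive contact form, $R$ is tangent to $B$, and $d\theta(R)>0$ off $B$. As in the SCR3BP, orbits in $B$ are called \emph{planar}, and the others \emph{spatial}.

A \emph{horseshoe} is a hyperbolic basic set other than a closed orbit. It has positive topological entropy and persists under perturbations.

\medskip

\textbf{Statement of results.} We begin with convex energy levels.

\begin{theorem}[convex levels with no section]\label{thm:convex}
Let $n\geq2$. Every $C^\infty$-neighbourhood of the round sphere in $\R^{2n+2}$ contains a strictly convex hypersurface whose Reeb flow has no hypersurface of section.
\end{theorem}

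These examples are limits of periodic flows. In dimension five, the absence of open books is the typical situation.

\begin{theorem}[generic flows are not adapted]\label{thm:generic}
For a generic $\alpha\in\mathcal C(\xi)$, the Reeb flow leaves no smooth closed $3$-dimensional contact submanifold of $M$ invariant. In particular, if $\dim M=5$, then a generic $\alpha$ is adapted to no open book.
\end{theorem}

This applies, for instance, to a generic convex hypersurface in $\R^6$, and to a generic perturbation of a low-energy level of the SCR3BP.

Call an invariant submanifold $B$ \emph{normally hyperbolic} if the linearized flow on $\nu=TM|_B/TB$ is uniformly hyperbolic. No comparison with the rates along $B$ is required.

\begin{theorem}[normal behaviour of the binding]\label{thm:normal}
If $\alpha$ is adapted to $(B,\theta)$, then $B$ is not normally hyperbolic. Consequently, an Anosov Reeb flow in dimension at least five is adapted to no open book.
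\end{theorem}

The Anosov condition is open, and holds for geodesic flows in negative curvature. In dimension three, transitive Anosov flows do have Birkhoff sections \cite{Fr}.

The lack of normal hyperbolicity is also what produces spatial dynamics. For a fixed open book supporting $\xi$, let $\mathcal G\subset\mathcal C(\xi)$ be the set of adapted forms. It is a Baire space (Lemma \ref{lem:strong}). Let $N_\alpha(T)$ be the number of simple hyperbolic spatial closed orbits of period less than $T$.

\begin{theorem}[generic spatial chaos]\label{thm:spatial}
Let $\dim M=5$, and let $(B,\theta)$ be any open book supporting $\xi$.
\begin{enumerate}
\item For every open neighbourhood $\mathcal N$ of $B$, the forms with a horseshoe in $\mathcal N\setminus B$ are open and dense in $\mathcal G$.
\item For every function $F:\R\to(0,\infty)$, a generic $\alpha\in\mathcal G$ satisfies
$$\limsup_{T\to\infty}N_\alpha(T)/F(T)=\infty.$$
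\end{enumerate}
\end{theorem}

The same holds among the IP Giroux forms of \cite{Mo}; see Remark \ref{rk:IP}.

\medskip

\textbf{Methods.} Theorem \ref{thm:convex} uses the conjugation method of Anosov--Katok \cite{AK,Ka}, in a toric form inspired by Le Roux--Seyfaddini \cite{LRS}. The obstruction, there and in Theorem \ref{thm:normal}, is that the Liouville measure of a binding of dimension at least three has zero asymptotic cycle in the sense of \cite{Sch}.

For Theorem \ref{thm:generic}, the difficulty is that the flow on an invariant submanifold of a generic flow need not be generic, so the entropy theorem of \cite{CDHR} does not apply to it. We replace that theorem by Proposition \ref{prop:connection}, whose hypotheses are inherited from $M$. Its proof adapts arguments of Oliveira \cite{Ol} and Le Calvez--Sambarino \cite{LCS}.

Theorem \ref{thm:spatial} combines Irie's closing lemma \cite{Ir} on the binding with the relation between rotation numbers and uniform hyperbolicity, which goes back to Johnson \cite{Jo}; see also \cite{Yo}. The passage from resonant circles to fast growth is a known device, cf.\ \cite{As}.

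\section{Convex levels with no section}

\textbf{An obstruction.} Fix a metric on $M$. For each $\varepsilon>0$, fix a finite cover $U_1,\dots,U_m$ of $M$ by open balls of diameter less than $\varepsilon$.

\begin{definition}
A form $\alpha$ has \emph{property} $(\mathrm P_\varepsilon)$ if there are finitely many disjoint open sets $O_j\subset M$, and closed $1$-forms $\sigma_j$ defined near $\overline O_j$, such that:
\begin{enumerate}
\item $|\sigma_j(R)-1|<\varepsilon$ on $\overline O_j$;
\item The orbit of every point outside $\bigcup_jO_j$ meets each of $U_1,\dots,U_m$.
\end{enumerate}
\end{definition}

By compactness, the meetings in (2) happen within a bounded time. So $(\mathrm P_\varepsilon)$ is an open condition on $\alpha$.

\begin{lemma}\label{lem:obstruction}
If $\alpha$ has property $(\mathrm P_{1/k})$ for all $k\geq1$, then it has no hypersurface of section.
\end{lemma}

\begin{proof}
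Let $P$ be one, and put $\Omega=\alpha\wedge d\alpha^{n-1}$. The form $d\alpha^n$ is nowhere zero on the interior of $P$, and orients $P$. By Stokes' theorem $\int_{\partial P}\Omega>0$, so some component $C$ of $\partial P$ has $\int_C\Omega\neq0$.

The image of $C$ is compact and nowhere dense. For small $\varepsilon=1/k$, it therefore misses one of the balls of the cover. Being invariant and connected, it lies in a single $O_j$. Since $R$ is tangent to $C$, we may contract the identity $\alpha\wedge\sigma_j\wedge d\alpha^{n-1}=0$ on $C$ with $R$. This gives
\begin{equation}\label{eq:exact}
\sigma_j(R)\,\Omega=\sigma_j\wedge d\alpha^{n-1}=-d(\sigma_j\wedge\alpha\wedge d\alpha^{n-2})\quad\text{on }C,
\end{equation}
where we use $n\geq2$. Hence $|\int_C\Omega|=|\int_C(1-\sigma_j(R))\Omega|\leq\varepsilon\int_C|\Omega|$. Letting $\varepsilon\to0$ gives a contradiction.
\end{proof}

\textbf{Conjugates of ellipsoids.} Now let $M=S^{2n+1}\subset\C^{n+1}$, with the standard action of $\T=(S^1)^{n+1}$, and write $\vartheta_j=\arg z_j$. For $a\in(0,\infty)^{n+1}$, the form
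$$
\alpha_a=\frac{\sum_j|z_j|^2d\vartheta_j}{\sum_ja_j|z_j|^2}
$$
defines $\xi_{std}$, and its Reeb flow is $z_j\mapsto e^{ia_jt}z_j$. Put
$$V_j=\{|z_j|^2>2/3\},\qquad j=0,\dots,n.$$
These sets are disjoint, and $d\vartheta_j$ is defined near $\overline V_j$.

\begin{lemma}\label{lem:spread}
Let $a$ be a positive multiple of a vector of distinct primes. Let $W_1,\dots,W_m\subset M$ be non-empty open sets. Then there is a diffeomorphism $h$ preserving $\alpha_a$ such that $h(\T z)$ meets every $W_k$, for every $z\notin\bigcup_jV_j$.
\end{lemma}

\begin{proof}
The flow of $\alpha_a$ is a circle action. It is free on the set $M^*$ of points with at least two non-zero coordinates, and the quotient $\varpi:M^*\to X$ is a connected symplectic manifold. A compactly supported Hamiltonian isotopy of $X$ lifts to an isotopy of $M$ preserving $\alpha_a$.

In the Legendrian sphere $S^n=M\cap\R^{n+1}$, consider
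$$E=\{x\in S^n:\ 0\leq x_j\leq\sqrt{2/3}\ \text{ for all }j\}\subset M^*.$$
If $z\notin\bigcup_jV_j$, then $\T z$ meets $\tau E$ for every $\tau\in\T$. The map $\varpi$ is injective on $\tau E$, so it embeds a neighbourhood of $\tau E$ in $\tau S^n$ as a Lagrangian submanifold of $X$.

Choose $\tau_1,\dots,\tau_m\in\T$ such that, for $k\neq l$ and $i\neq j$, the pair formed by the $i$-th and $j$-th entries of $\tau_k\tau_l^{-1}$ is not on the circle $\{(e^{ia_it},e^{ia_jt})\}$. Then the compact sets $E_k=\varpi(\tau_kE)$ are pairwise disjoint.

The gradient of $\sum_ix_i$ on $S^n$ has components $Y_j=1-x_j\sum_ix_i$. On $E$, we have $Y_j>0$ where $x_j=0$. Where $x_j=\sqrt{2/3}$, we have $Y_j\leq1-\frac{2+\sqrt2}{3}<0$. So the flow of $Y$ maps $E$ into itself, and contracts it to the point with equal coordinates. Let $e_k\in E_k$ be the corresponding point.

In a Weinstein neighbourhood of the Lagrangian containing $E_k$, take the Hamiltonian $\langle p,Y(q)\rangle$, and cut it off outside a small neighbourhood of $E_k$. Its flow agrees with that of $Y$ on $E_k$ for all positive times. Taking the supports disjoint, we get a Hamiltonian flow on $X$ which contracts each $E_k$ to $e_k$.

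Since $X$ is connected, some compactly supported Hamiltonian diffeomorphism sends each $e_k$ into $\varpi(W_k\cap M^*)$. Precomposing it with the contracting flow at a large time, we obtain one which sends each $E_k$ into $\varpi(W_k\cap M^*)$. Let $h$ be its lift. For $z\notin\bigcup_jV_j$, the set $h(\T z)$ is a union of fibers of $\varpi$, and its projection meets $\varpi(W_k\cap M^*)$. Hence it meets $W_k$.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{thm:convex}]
Let $\mathcal A\subset\mathcal C(\xi_{std})$ be the closure of the set of forms $g_*\alpha_a$, where $g$ is a contactomorphism preserving the co-orientation. It is a Baire space containing the round form. We claim that $(\mathrm P_\varepsilon)$ is dense in $\mathcal A$.

It suffices to approximate $g_*\alpha_a$ when $a$ is as in Lemma \ref{lem:spread}, because such vectors are dense by the prime number theorem. Apply the lemma with $W_k=g^{-1}(U_k)$. As $a'\to a$, we have
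$$(gh)_*\alpha_{a'}\longrightarrow g_*h_*\alpha_a=g_*\alpha_a.$$
Take $a'$ with rationally independent entries. Then the $\alpha_{a'}$-orbit of every point $z$ is dense in $\T z$. So $(gh)_*\alpha_{a'}$ has property $(\mathrm P_\varepsilon)$, with $O_j=gh(V_j)$ and $\sigma_j=(gh)_*(d\vartheta_j/a_j')$. This proves the claim.

By Lemma \ref{lem:obstruction}, a generic element of $\mathcal A$ has no hypersurface of section. In particular, there are such forms $f\alpha_{(1,\dots,1)}$ with $f$ arbitrarily $C^\infty$-close to $1$. They are realized by the hypersurfaces $\{\sqrt{f(z)}\,z: z\in S^{2n+1}\}$, which are close to the round sphere and hence strictly convex.
\end{proof}

\section{Invariant three-manifolds of generic flows}

\textbf{Local perturbations.} We will use the following standard way of perturbing a Poincar\'e map.

\begin{lemma}\label{lem:perturb}
Let $[0,\delta]\times D$ be a flow box in which $\alpha=dt+\lambda_0$, where $\lambda_0$ is the standard Liouville form on a ball $D\subset\R^{2n}$. Let $K(t,z)$ be a small function supported in the interior of the box. Then $\alpha+Kdt$ is a contact form, and its flow crosses the box along the Hamiltonian isotopy of $K$. There are diffeomorphisms $\Psi_K$, tending to the identity as $K\to0$, with $\Psi_K^*(\alpha+Kdt)\in\mathcal C(\xi)$.

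Suppose that an invariant contact submanifold $B$ meets the box in $\{w=0\}$, where $z=(u,w)\in\R^{2n-2}\times\R^2$, and that $\partial_wK=0$ there. Then $B$ remains invariant, and $\Psi_K(B)=B$.
\end{lemma}

\begin{proof}
The kernel of $d\lambda_0+dK\wedge dt$ is spanned by $\partial_t+X_K$, where $X_K$ is the Hamiltonian vector field of $K(t,\cdot)$. Let $\Psi_K$ come from Gray's isotopy for the path $\alpha+sKdt$. In the second situation, $X_K$ is tangent to $B$. For every $s$, the symplectic normal bundle of $B$ in the box is the $w$-plane, on which $Kdt$ vanishes. So Gray's vector field is tangent to $B$ too.
\end{proof}

Such boxes exist around every point, by Darboux's theorem on a local section (in its relative form at points of $B$). The properties considered below are invariant under diffeomorphisms, so we suppress $\Psi_K$.

\smallskip

\textbf{Connections in dimension three.} A \emph{connection} is a non-closed orbit in $W^u(\gamma)\cap W^s(\gamma')$, where $\gamma,\gamma'$ are hyperbolic closed orbits, possibly equal. In dimension three, an elliptic orbit with irrational rotation number has a Birkhoff normal form $w\mapsto e^{i(\omega+\tau|w|^2+\cdots)}w$. We call $\tau$ its \emph{twist}.

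\begin{proposition}\label{prop:connection}
Consider a Reeb flow on a closed $3$-manifold. Assume that all closed orbits and their iterates are non-degenerate, and that every elliptic orbit has non-zero twist. Then the flow has a connection.
\end{proposition}

We need a theorem of Mather \cite{Ma}. Let $f$ be a homeomorphism of a closed oriented surface, preserving the orientation and a finite non-atomic measure of full support. A periodic point is \emph{sectorial} if it has a neighbourhood which is a finite union of sectors, on each of which an iterate of $f$ is conjugate to the germ of $(x,y)\mapsto(2x,y/2)$ on a closed quadrant. Assume that all periodic points are sectorial, and that no stable branch meets an unstable one. Then:
\begin{enumerate}
\item[(M1)] All branches of a periodic point $p$ have the same closure $K(p)$;
\item[(M2)] No periodic component of the complement of $K(p)$ has a periodic prime end.
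\end{enumerate}
We use this through the following consequence.
\begin{enumerate}
\item[(M3)] If a saddle $q$ lies in $K(p)$, then every branch of $p$ meets every open quadrant at $q$, arbitrarily close to $q$.
\end{enumerate}
Indeed, otherwise a small open quadrant at $q$ misses $K(p)$, by (M1). It lies in a periodic component of the complement, and an arc in the quadrant ending at $q$ defines a periodic prime end.

\begin{proof}[Proof of Prop.\ \ref{prop:connection}]
Suppose first that there is an elliptic orbit. By Moser's theorem \cite{Mos}, its Poincar\'e map has invariant circles with different rotation numbers, which bound an annulus on which it is a monotone twist map. Fix a rational rotation number in between. The minimizing periodic orbits with this rotation number are finite in number, by non-degeneracy. By Aubry--Mather theory, neighbouring ones are joined by heteroclinic orbits \cite{Ba}. Their limits are not elliptic, since elliptic orbits with non-zero twist are Lyapunov stable \cite{Mos}. So there is a connection.

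Suppose now that all closed orbits are hyperbolic and that there is no connection. We may assume the manifold to be connected. A non-degenerate Reeb flow has two or infinitely many simple closed orbits \cite{CDR}, and in the first case both are elliptic \cite{CHHL}. So ours has infinitely many. It is vacuously Kupka--Smale, and therefore has a Birkhoff section \cite{CM}.

Collapse each boundary circle of the section to a point. We obtain a closed oriented surface $S$, on which the return map is a homeomorphism $f$ preserving the measure $d\alpha$. The interior periodic points are saddles. The collapsed points are sectorial, as in \cite{Fr}. Indeed, the local stable and unstable manifolds of a boundary orbit cut a collar of the boundary circle into finitely many sectors, and sliding along the flow identifies each sector with a quadrant of a disk transverse to that orbit. Mather's theorem therefore applies.

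Fix $N>\dim H_1(S;\Z_2)$. We will find loops $u_1,\dots,u_N$ and $s_1,\dots,s_N$ with
\begin{equation}\label{eq:delta}
u_i\cdot s_j=\delta_{ij}\pmod 2,
\end{equation}
which is impossible. By Ramsey's theorem, there are distinct interior saddles $p_0,\dots,p_N$ such that either $p_i\in K(p_j)$ for all $i<j$, or $p_i\notin K(p_j)$ for all $i<j$. Replace $f$ by an iterate which fixes these points and their branches. Near each $p_i$, take topological coordinates in which $f(x,y)=(2x,y/2)$, and put
$$Q_i=\{0\leq x,y\leq1,\ xy\leq\tfrac1{10}\}.$$
By rescaling the coordinates, $Q_i$ can be made as small as we like. A point of $Q_i$ whose preimage is not in $Q_i$ has $y>\frac12$. A point whose image is not in $Q_i$ has $x>\frac12$. The two parts $Q_i\cap\{y>\frac12\}$ and $Q_i\cap\{x>\frac12\}$ are connected and disjoint.

\emph{First case: $p_0\in K(p_j)$ for all $j\geq1$.} Choose $Q_0$ disjoint from $p_1,\dots,p_N$. By (M3), all four branches of $p_j$ meet $Q_0$. Follow the two unstable branches from $p_j$ up to their first points in $Q_0$. These points have $y>\frac12$, and joining them inside $Q_0\cap\{y>\frac12\}$ gives a loop $u_j$. Define $s_j$ in the same way from the stable branches, closing it inside $Q_0\cap\{x>\frac12\}$. As there are no connections, $u_i$ and $s_j$ are disjoint for $i\neq j$. The loops $u_j$ and $s_j$ meet only at $p_j$, where they cross. This gives (\ref{eq:delta}).

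\emph{Second case: $p_i\notin K(p_j)$ for all $i<j$.} We construct the loops successively. Choose $Q_i$ disjoint from $K(p_j)$ for all $j>i$, and from all earlier loops. By (M3), the two branches of $p_i$ which border $Q_i$ return to $Q_i$ after leaving it. Their first return points are off the axes, and have $y>\frac12$ for the unstable branch and $x>\frac12$ for the stable one. Join these points to $p_i$ by straight segments, to get loops $u_i$ and $s_i$.

These two loops meet only at $p_i$. There we see, in cyclic order, the unstable branch, the segment of $s_i$, the segment of $u_i$, and the stable branch. So they cross. Loops with different indices are disjoint, by the choice of the $Q_i$ and the absence of connections. This gives (\ref{eq:delta}) again.
\end{proof}

\textbf{Distinguished curves.} We return to $\dim M=2n+1\geq5$. Let $\gamma$ be a simple closed orbit, with Poincar\'e map $\Phi$. Let $\lambda$ be a simple real multiplier with $|\lambda|>1$, such that no $\lambda^k$ with $k\geq2$ is a multiplier. This is an open condition. Then there is a germ of smooth $\Phi$-invariant curve tangent to the eigenline of $\lambda$. It depends continuously on $\alpha$, and smoothly on parameters \cite{CFL}.

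This germ is unique. We recall why, since this is where smoothness matters. By Sternberg's theorem in dimension one, any such curve has a smooth parametrization with $\Phi(c(t))=c(\lambda t)$. By non-resonance, $c'(0)$ determines the Taylor series of $c$. If $c,\tilde c$ have the same Taylor series, and $L$ is a Lipschitz constant of $\Phi$, then for every $r$
$$|c(t)-\tilde c(t)|\leq L^j\,|c(\lambda^{-j}t)-\tilde c(\lambda^{-j}t)|\leq C_rL^j|\lambda|^{-jr}.$$
For large $r$, this tends to zero as $j\to\infty$.

The union of the orbits through this curve is an immersed surface $Z^u(\gamma,\lambda)$. Reversing time, we define $Z^s(\gamma,\lambda)$ for $|\lambda|<1$.

\begin{lemma}\label{lem:generic}
A generic $\alpha\in\mathcal C(\xi)$ has the following properties.
\begin{enumerate}
\item[(G1)] The multipliers $\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}$ of each simple closed orbit satisfy $\prod_j\lambda_j^{k_j}\neq1$ for all $k\in\Z^n\setminus\{0\}$.
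\item[(G2)] For each multiplier on the unit circle, the restriction of the Birkhoff normal form to the corresponding eigenplane has non-zero twist.
\item[(G3)] No non-closed orbit lies both in some $Z^u(\gamma,\lambda)$ and in some $Z^s(\gamma',\lambda')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Properties (G1) and (G2) are countably many open and dense conditions on the jets of the Poincar\'e maps. Every small change of such a jet is realized by Lemma \ref{lem:perturb}, so they are generic by the usual argument \cite{Ro,Ta}.

For (G3), the data $(\gamma,\lambda,\gamma',\lambda')$ persist under perturbation. Countably many open sets of forms, each with a continuous choice of such data, account for all possibilities. Fix one of them. Choose finite unions of compact arcs $D^u\subset Z^u\setminus\gamma$ and $D^s\subset Z^s\setminus\gamma'$, depending continuously on $\alpha$, which meet all non-closed orbits of $Z^u$ and $Z^s$ respectively. Write $\varphi^t$ for the flow. For each $T$, it is an open condition that the map
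\begin{equation}\label{eq:ev}
D^u\times[-T,T]\times D^s\to M\times M,\qquad(p,t,q)\mapsto(\varphi^t(p),q),
\end{equation}
miss the diagonal. We show that this condition is dense.

An orbit which violates it is asymptotic to $\gamma$ and $\gamma'$. So there is a small flow box, disjoint from $\gamma$ and $\gamma'$, which it crosses exactly once. Apply Lemma \ref{lem:perturb} there, with $K$ linear in $z$ near the orbit. This does not change the germs at $\gamma$ and $\gamma'$. It translates the sheet of $Z^u$ through the orbit, relative to the sheet of $Z^s$, in any of the $2n$ directions transverse to the flow.

By compactness, finitely many such $K$ give a finite-dimensional family of forms for which the parametrized map (\ref{eq:ev}) is transverse to the diagonal. The domain of (\ref{eq:ev}) has dimension $3$, and the diagonal has codimension $2n+1\geq5$. By Sard's theorem, the map misses the diagonal for almost all small parameters.
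\end{proof}

\begin{proof}[Proof of Thm.\ \ref{thm:generic}]
Let $\alpha$ be as in Lemma \ref{lem:generic}, and let $Y$ be a smooth closed invariant contact $3$-submanifold. The flow on $Y$ is the Reeb flow of $\alpha|_Y$. At a closed orbit in $Y$, the plane $\xi\cap TY$ is symplectic and invariant under the linearized Poincar\'e map. By (G1), it belongs to a pair $\lambda_j^{\pm1}$ which is either real and off the unit circle, or on the unit circle and not a root of unity. So the flow on $Y$ is non-degenerate.

Consider an orbit which is elliptic in $Y$, with multipliers $e^{\pm i\omega}$. Use Birkhoff coordinates of high order on a local section in $M$. In them, $Y$ is the graph of a smooth map over the eigenplane. A non-zero leading Taylor term of this map would make some $e^{ik\omega}$ equal to one of the other multipliers, which (G1) excludes. So $Y$ is tangent to the eigenplane to high order, and the twist of the orbit in $Y$ is non-zero by (G2).

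By Proposition \ref{prop:connection}, the flow on $Y$ has a connection from some $\gamma$ to some $\gamma'$. The unstable manifold of $\gamma$ in $Y$ is smooth, so by uniqueness it is one of the $Z^u(\gamma,\lambda)$. Likewise, the stable manifold of $\gamma'$ in $Y$ is one of the $Z^s(\gamma',\lambda')$. This contradicts (G3).
\end{proof}

\section{Dynamics near the binding}

\textbf{The vertical rotation.} Let $\alpha$ be adapted to $(B,\theta)$. The coordinate $w$ trivializes $\nu$. We may also identify $\nu$ with the symplectic complement of $\xi\cap TB$ in $\xi|_B$. There $d\alpha=\kappa\,dw_1\wedge dw_2$ with $\kappa>0$, and this area form is preserved by the linearized flow $A^t$. Over an orbit $b(t)$ in $B$, the angle $\phi$ of a line in $\nu$ evolves by
\begin{equation}\label{eq:angle}
\dot\phi=a(b(t),\phi),\qquad a(b,\phi)=\lim_{r\to0}d\theta(R)(b,re^{i\phi})\geq0.
\end{equation}
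The function $a$ is smooth, and $\pi$-periodic in $\phi$.

\begin{proof}[Proof of Thm.\ \ref{thm:normal}]
Suppose that $\nu=E^s\oplus E^u$ is a hyperbolic splitting. Since area is preserved, both summands are lines. Let $\phi^u:B\to\R/\pi\Z$ be the angle of $E^u$, and let $\psi:B\to\R/\pi\Z$ be a smooth map uniformly close to it. Then $\phi^u-\psi$ is a continuous real function, with a continuous derivative along the flow. This derivative has integral zero for the invariant volume form $\Omega=\alpha\wedge d\alpha^{n-1}$ of $B$. Hence, as in (\ref{eq:exact}),
$$\int_Ba(b,\phi^u(b))\,\Omega=\int_Bd\psi(R)\,\Omega=\int_Bd\psi\wedge d\alpha^{n-1}=0.$$
Since $a\geq0$, the angle $\phi^u$ is constant along every orbit.

Lift the angles along one orbit, so that the angle $\phi^s$ of $E^s$ lies in $(\phi^u,\phi^u+\pi)$. It stays a definite distance from both ends. A solution of (\ref{eq:angle}) which starts in $(\phi^u,\phi^s)$ is non-decreasing and stays below $\phi^s$. So the corresponding line does not approach $E^u$, which contradicts hyperbolicity.

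Now let the flow be Anosov, with $\xi=\mathcal E^s\oplus\mathcal E^u$, and suppose that it is adapted. The splitting $\xi|_B=(\xi\cap TB)\oplus\nu$ is continuous and invariant. So the $\nu$-component of a stable vector is stable, and similarly for unstable vectors. Thus $\nu=(\nu\cap\mathcal E^s)\oplus(\nu\cap\mathcal E^u)$ is a hyperbolic splitting, which we have just excluded.
\end{proof}

\textbf{Perturbing adapted forms.} Let $\rho$ be a smooth function on $M$, equal to $|w|^2$ near $B$. For small $s$, put
$$\alpha_s=\frac{\alpha}{1+s\rho}.$$
Its Reeb vector field is $R+sX_\rho$, where $X_\rho$ is the contact vector field with $\alpha(X_\rho)=\rho$. We have $i_{X_\rho}d\alpha=d\rho(R)\alpha-d\rho$. It follows that $X_\rho$ vanishes on $B$, and that $d\theta(X_\rho)=c(b)+O(|w|)$, where $c=2/\kappa\geq c_0>0$. So the planar flow does not depend on $s$, and (\ref{eq:angle}) becomes
\begin{equation}\label{eq:angles}
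\dot\phi=a(b(t),\phi)+s\,c(b(t)).
\end{equation}

Call $\alpha\in\mathcal G$ \emph{strict} if $d\theta(R)$ has a positive lower bound on $M\setminus B$. Let $\mathcal X\subset\mathcal C(\xi)$ be the closed set of forms whose Reeb vector field is tangent to $B$.

\begin{lemma}\label{lem:strong}
The strict forms are open in $\mathcal X$ and dense in $\mathcal G$. In particular, $\mathcal G$ is a Baire space. If $\alpha$ is strict, then every form $e^h\alpha|_B$ with $h$ small is the restriction of a strict form close to $\alpha$.
\end{lemma}

\begin{proof}
For vector fields $X$ tangent to $B$, we have $|d\theta(X)|\leq C\|X\|_{C^1}$. This gives openness. If $\alpha\in\mathcal G$, then $\alpha_s$ is strict for small $s>0$. Indeed, $d\theta(X_\rho)\geq c_0/2$ near $B$, and $d\theta(R)$ has a positive lower bound elsewhere.

For the last claim, extend $h$ by means of a cut-off function and a tubular projection whose fibers are tangent to the symplectic normal bundle. The extension $H$ satisfies $dH|_\nu=0$ along $B$, and hence $e^H\alpha\in\mathcal X$.
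\end{proof}

\textbf{Vertically elliptic orbits.} A planar closed orbit is \emph{vertically elliptic} if its monodromy on $\nu$ has non-real eigenvalues.

\begin{proposition}\label{prop:elliptic}
Let $\alpha\in\mathcal G$, and let $\Gamma$ be a set of closed orbits whose union is dense in $B$. For every small $\varepsilon>0$, there is $s\in[-\varepsilon,\varepsilon]$ such that some $\gamma\in\Gamma$ is vertically elliptic for $\alpha_s$.
\end{proposition}

\begin{proof}
Suppose not, and fix $\gamma\in\Gamma$, of period $T$. For every $|s|\leq\varepsilon$, the monodromy has a real eigenvector. So the translation number of the time-$T$ map of (\ref{eq:angles}) lies in $\pi\Z$. Being continuous in $s$, it is a constant $k\pi$. Hence there are solutions $\phi_\pm$ for $s=\pm\varepsilon$ with $\phi_\pm(t+T)=\phi_\pm(t)+k\pi$.

Let $\Lambda>0$ be a Lipschitz constant of $a$ in $\phi$. The function $d=\phi_+-\phi_-$ is periodic and satisfies
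$$\dot d\geq2\varepsilon c_0-\Lambda\operatorname{dist}(d,\pi\Z).$$
It can cross $\pi\Z$ only upwards, so it avoids $\pi\Z$, and we may assume that $0<d<\pi$. Evaluating at its extrema gives $\eta\leq d\leq\pi-\eta$, where $\eta=2\varepsilon c_0/\Lambda$.

Let $\phi$ solve the equation for $s=0$, with $\phi(t_0)\in[\phi_-(t_0),\phi_+(t_0)]$. Both $e=\phi_+-\phi$ and $e=\phi-\phi_-$ satisfy $\dot e\geq\varepsilon c_0-\Lambda|e|$. Therefore
$$e(t_0+1)\geq\eta':=\varepsilon c_0\,(1-\exp(-\Lambda))/\Lambda.$$
So $A^1$ maps the cone $[\phi_-,\phi_+]$ over $\gamma(t_0)$ into the cone over $\gamma(t_0+1)$, at angular distance at least $\eta'$ from its boundary. It thus contracts the Hilbert metrics of these cones by a factor $\mu<1$, which depends only on $\eta$ and $\eta'$.

At distance at least $\eta'$ from the boundary, the Hilbert metric is comparable to the angle. So the projectivization of $A^t$ has derivative at most $C\mu^t$ at the central direction of the cone, spanned by a unit vector $v$. As $A^t$ preserves area, this derivative is comparable to $|A^tv|^{-2}$. We conclude that
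$$\|A^t(b)\|\geq C'\mu^{-t/2},\qquad t\geq0,$$
for all $b\in\gamma$, with positive constants independent of $\gamma$. By density, this holds for all $b\in B$.

For a continuous area-preserving cocycle of rank two over a compact base, such uniform exponential growth is equivalent to uniform hyperbolicity \cite{Yo}. This contradicts Theorem \ref{thm:normal}.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{thm:spatial}]
The condition in (1) is open. So is, for each $j$, the condition that $N_\alpha(T)>jF(T)$ for some $T>j$. It suffices to show that they are dense. We start from a strict form. All the perturbations below are small and keep $B$ invariant, so by Lemma \ref{lem:strong} they stay in $\mathcal G$.

\emph{Step 1: a saddle-center.} For a generic contact form on the $3$-manifold $B$, the closed orbits are dense \cite{Ir} and non-degenerate, and the elliptic ones have non-zero twist. Each elliptic orbit is then accumulated by hyperbolic ones, as in the first paragraph of the proof of Proposition \ref{prop:connection}. By Lemma \ref{lem:strong}, we may therefore assume that the orbits which are hyperbolic in $B$ are dense in $B$. By Proposition \ref{prop:elliptic}, we may further assume that one of them, $\gamma$, is vertically elliptic.

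Take Darboux coordinates $(x,y,w)\in\R^2\times\C$ on a local section at $\gamma$, in which $B=\{w=0\}$ and the Poincar\'e map $\Phi$ has linear part
$$\Phi_0(x,y,w)=(\lambda x,\lambda^{-1}y,e^{i\omega}w),\qquad|\lambda|>1.$$
Applying Lemma \ref{lem:perturb} with a multiple of $|w|^2$, we make $\omega/2\pi$ irrational.

\emph{Step 2: an invariant vertical disk.} The only resonant monomials are now the products of powers of $xy$ and $|w|^2$. For every $N$, Birkhoff's procedure gives coordinates in which $\Phi$ agrees up to order $N$ with
$$\Phi_N=\Phi_0\circ\big(\text{time-one map of a polynomial in }xy\text{ and }|w|^2\big).$$
Since $\Phi$ preserves $\{w=0\}$, no Hamiltonian in this procedure has terms linear in $w$. So $B$ is still $\{w=0\}$. After a perturbation by a multiple of $|w|^4$, we may assume that the restriction of $\Phi_N$ to the plane $\Pi=\{x=y=0\}$ has non-zero twist.

The germ $\Phi^{-1}\Phi_N$ preserves $\{w=0\}$, and is tangent to the identity to order $N$. Consider the isotopy $z\mapsto t^{-1}\Phi^{-1}\Phi_N(tz)$, $t\in[0,1]$. Its Hamiltonian $K_t$ vanishes to order $N$ at the origin, and $\partial_wK_t=0$ on $\{w=0\}$. Given $r$, take $N>r$. A radial cut-off of $K_t$ to a tiny ball is then arbitrarily $C^r$-small. By Lemma \ref{lem:perturb}, we may thus assume that $\Phi=\Phi_N$ near the origin.

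Now a disk in $\Pi$ is invariant, and it meets $B$ only at its center. Along it, $d\Phi$ acts on the $(x,y)$-plane by diagonal matrices close to $\operatorname{diag}(\lambda,\lambda^{-1})$.

\emph{Step 3: breaking a resonant circle.} Write $I=|w|^2/2$ and $\vartheta=\arg w$. As the twist is non-zero, there are arbitrarily small circles $\{I=I_0\}\subset\Pi$ on which $\Phi$ is a rational rotation, by $2\pi l/p$ in lowest terms. Near such a circle, $\Phi|_\Pi$ is this rotation composed with the time-one map of a function $H_0(I)$, where $H_0'(I_0)=0\neq H_0''(I_0)$.

Given $m\geq1$, replace $H_0$ by
$$H_0(I)+\varepsilon\chi(I)\cos(mp\vartheta),$$
where $\chi$ is a cut-off function equal to $1$ near $I_0$, and $\varepsilon$ is small depending on $m$. This function is invariant under the rotation. It has $mp$ saddles, joined in a cycle by separatrices. They form $m$ hyperbolic periodic orbits of period $p$ for the new map of $\Pi$.

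Next, choose one point on each orbit of separatrices. Compose with small Hamiltonian maps, supported near these points, which fix them and rotate the tangent planes. This makes the connections through these points transverse, and so creates a horseshoe near the circle.

The total change of $\Phi|_\Pi$ is generated by a small Hamiltonian $k_t(w)$, supported near the circle. Apply Lemma \ref{lem:perturb} with $\beta(x,y)k_t(w)$, where $\beta$ is a fixed cut-off function equal to $1$ near the origin. This perturbation vanishes near $B$. It keeps $\Pi$ invariant, and does not affect the derivative in the $(x,y)$-directions along $\Pi$.

Hence the horseshoe and the $m$ periodic orbits are hyperbolic for the flow on $M$. They are spatial, and they lie in $\mathcal N$ if $I_0$ is small. This proves (1). The periods of the $m$ orbits are less than some $T>j$, which depends on $p$ but not on $m$. Taking $m>jF(T)$ proves (2).
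\end{proof}

\begin{remark}[IP Giroux forms]\label{rk:IP}
In \cite{Mo}, one also asks that $\alpha|_B$ be adapted to some open book on $B$, with a given planar page and monodromy. Let $\mathcal G'\subset\mathcal G$ be the set of such forms. We claim that the interior of $\mathcal G'$ in $\mathcal G$ is dense in $\mathcal G'$, so that Theorem \ref{thm:spatial} holds for $\mathcal G'$ too.

Let $\alpha\in\mathcal G'$, and let $L\subset B$ be the binding of its open book on $B$. First make $\alpha$ strict, which does not change $\alpha|_B$. Then apply the same deformation to $\alpha|_B$ along $L$, and extend it to $M$ by Lemma \ref{lem:strong}. For small $s>0$, the new form on $B$ is strict. The orbits in $L$ do not have the multiplier $1$ when $s$ avoids a discrete set, because (\ref{eq:angles}) is strictly monotone in $s$. Every nearby form on $B$ then has a link of closed orbits close to $L$. After a diffeomorphism close to the identity, its Reeb vector field is tangent to $L$, and so it is transverse to the pages by strictness. This proves the claim.
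\end{remark}

\smallskip

\textbf{Discussion and outlook.} By Theorems \ref{thm:convex} and \ref{thm:generic}, an open book like that of the SCR3BP cannot be obtained from convexity, or from genericity. An invariant binding has to be supplied by the problem itself, for instance through a symmetry.

Our results have the following limits. Theorem \ref{thm:generic} concerns smooth contact bindings, as in Giroux's definition. Smoothness cannot be dropped from its first statement, since finitely differentiable invariant manifolds with dominating normal hyperbolicity persist. Such manifolds are never bindings, by Theorem \ref{thm:normal}. We do not know whether a generic flow has no $C^1$ hypersurface of section, as the examples of Theorem \ref{thm:convex} do not. In dimension at least seven, Theorem \ref{thm:generic} rules out only those open books whose binding contains an invariant contact $3$-manifold, such as the iterated ones.

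Finally, Theorem \ref{thm:spatial} gives spatial horseshoes for arbitrarily small perturbations of the SCR3BP which keep the planar problem invariant, for every mass ratio and every energy below the first critical value. It does not decide whether the unperturbed problem has them.

\end{document}
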